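# The Poonen–Voloch conjecture and Skolem's conjecture over global function fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a closed subscheme of an arbitrary abelian variety $A$ over a global function field. We prove that an adelic point of $X$ which is a limit of rational points of $A$ is a limit of rational points of $X$, as conjectured by Poonen and Voloch. The same method proves Skolem's exponential local-global principle over global function fields, in every rank. It also completes the proof that the Brauer–Manin obstruction is the only obstruction to weak approximation on curves of genus at least 2 over these fields.

## 1. Introduction

Let $K$ be a global function field of characteristic $p$ with constant field $k=\mathbb F_q$. Let $\Omega$ be a set of places of Dirichlet density one. Poonen and Voloch [PV, Conjecture C] conjectured that, for every closed subscheme $X$ of every abelian variety $A/K$,

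$$\overline{X(K)}=\overline{A(K)}\cap\prod_{v\in\Omega}X(K_v)\qquad\text{inside }\prod_{v\in\Omega}A(K_v).\tag{1}$$

The multiplicative counterpart is Skolem's conjecture [Sk]: a system of purely exponential equations that is solvable modulo every nonzero ideal is solvable.

### Previous results

* Poonen and Voloch proved (1) when $A_{\bar K}$ has no nonzero isotrivial quotient, $X_{\bar K}$ contains no positive-dimensional coset, and $A(K^{\rm sep})[p^\infty]$ is finite.
* Creutz [C], working with all places, removed the last two hypotheses. The hypothesis on isotrivial quotients remained.
* Creutz and Voloch [CV2] proved $X(\mathbb A_K)^{\rm Br}=X(K)$ for nonisotrivial curves of genus at least 2. For constant curves they proved it when the genus of $K$ is less than that of $X$ [CV1]. See [CPV] for partial results on isotrivial curves.
* Sun proved Skolem's conjecture over $K$ for certain classes of subvarieties [Su1], and when the unknowns lie in a rank-one subgroup of $K^\times$ [Su2].

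### New results

Let $G/K$ be a semiabelian variety and $\Gamma\subset G(K)$ a finitely generated group, with profinite completion $\widehat\Gamma$. For all but finitely many $v$, the group $\Gamma$ lies in a profinite subgroup of $G(K_v)$. This gives a continuous map $\widehat\Gamma\to G(K_v)$, $x\mapsto x_v$.

**Theorem A.** *Assume one of the following.*

* (a) *$G$ is any abelian variety and $\Gamma=G(K)$.*
* (b) *$G$ is a torus and $\Gamma$ is any finitely generated subgroup.*
* (c) *$G$ is defined over $k$ and $\Gamma$ is stable under its Frobenius endomorphism.*

*Let $X\subset G$ be a closed $K$-subscheme. If $x\in\widehat\Gamma$ satisfies $x_v\in X(K_v)$ for a set of places of density one, then $x$ lies in the closure of $X(K)\cap\Gamma$ in $\widehat\Gamma$.*

**Corollary B.** *The Poonen–Voloch conjecture is true.*

**Corollary C (Skolem's conjecture).** *Let $R$ be a ring of $S$-integers of $K$, let $\Gamma\subset(R^\times)^m$ be a subgroup, and let $f_1,\dots,f_r\in R[X_1^{\pm1},\dots,X_m^{\pm1}]$. If $f_1=\dots=f_r=0$ has a solution in $\Gamma$ modulo every nonzero ideal of $R$, then it has a solution in $\Gamma$.*

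**Corollary D.** *$X(K)$ is dense in $X(\mathbb A_K)^{\rm Br}$ in each of these cases.*

1. *$X$ is a closed subscheme of an abelian variety with finite Tate–Shafarevich group.*
2. *$X$ is any smooth projective geometrically integral curve of genus at least 2.*

Part 2 is unconditional, and its new case is that of isotrivial curves. Together with [CV2], it answers the question of Scharaschkin and Skorobogatov over global function fields.

### The method

The starting point is the idea of [CV1]. An adelic point of a constant variety has a part seen by Frobenius descent, which forces global behaviour. It also has a *reduced* part, with coordinates in the residue fields, which is governed by the isogenies $F^n-1$. The reduced part was the obstacle.

We apply Frobenius descent a second time, to global points of height $O(q^n)$ that represent the reduced part modulo $F^n-1$. This produces auxiliary functions that are high $p$-th powers. Counting their zeros, as in the Stepanov–Bombieri method [B], forces suitably corrected representatives onto the subvariety.

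### Quoted theorems

Besides standard facts, the proof of Theorem A uses two forms of the Mordell–Lang theorem.

**Theorem MS** (Moosa–Scanlon [MS]). *Let $G/k$ be semiabelian with Frobenius $F$. Let $\Gamma\subset G(K)$ be finitely generated and $F$-stable, and let $W\subset G_{\bar K}$ be closed. Then $W\cap\Gamma$ is a finite union of sets*
$$\Big\{a_0+\sum_{i=1}^rF^{m_i}a_i+\eta\ :\ m_i\in l_i\mathbb Z_{\ge0},\ \eta\in H\Big\},$$
*where $l_i\ge1$, $H$ is a subgroup of $\Gamma$, and each $a_i\in G(\bar K)$ has a positive multiple in $\Gamma$.*

**Theorem H** (Hrushovski [H, Theorem 1.1]). *Let $A$ be an abelian variety over an algebraically closed field of characteristic $p$. Let $Y\subset A$ be an irreducible closed subvariety that meets a finitely generated subgroup in a dense set. Then $Y$ is a translate of $f^{-1}(Y_0)$, where $f$ is a homomorphism from an abelian subvariety of $A$ to an abelian variety $A_0$, and both $A_0$ and $Y_0\subset A_0$ are defined over $\bar{\mathbb F}_p$.*

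## 2. Preliminaries

Write $K=k(D)$, with $D$ a smooth affine curve that we shrink when convenient. Let $k_v\subset K_v$ be the residue field at $v$. The extension $K_v/K$ is separable, and a separating element of $K$ is a $p$-basis of $K_v$.

The *locus* of a point $z$ over a field $E$ is the smallest closed $E$-subvariety containing it. Its dimension is $\operatorname{trdeg}_EE(z)$. We use freely that profinite completion is exact on finitely generated abelian groups, and that subgroups of such groups are closed in the profinite topology.

For $x\in\widehat\Gamma$, let $d(x)$ be the least dimension of a closed $W\subset G$ such that $x\in\overline{W\cap\Gamma}$. This number is unchanged if we extend $K$ or translate $x$ by an element of $\Gamma$.

**Lemma 1.**

1. *Let $T$ be a nonempty set of places. Suppose $d(x)\le\dim Z$ for every closed $Z$ containing $x_v$ for all $v\in T$. Then $x\in\overline{Z\cap\Gamma}$ for every such $Z$.*
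2. *Let $\varphi:G\to G'$ be an isogeny, with $\varphi(\Gamma)$ of finite index in $\Gamma'\subset G'(K)$. Then $d(x)\le d(\varphi x)$. In particular $d(x)\le d(Nx)$ for $N\ge1$.*

*Proof.* (1) Choose an irreducible $W$ of dimension $d(x)$ with $x\in\overline{W\cap\Gamma}$. By continuity $x_v\in W\cap Z$ for $v\in T$. Hence $\dim(W\cap Z)\ge\dim W$, so $W\subset Z$.

(2) Suppose $y_i\in W\cap\Gamma'$ tend to $\varphi x$. Since $\varphi(\Gamma)$ has finite index, eventually $y_i=\varphi z_i$ with $z_i\in\Gamma$. A subsequence of $(z_i)$ tends to $x+\eta$, where $\eta\in\ker(\widehat\Gamma\to\widehat{\Gamma'})=\Gamma\cap\ker\varphi$. The corresponding points $z_i-\eta\in\varphi^{-1}(W)$ tend to $x$. ∎

For a set $T$ of places, let $T(n)$ be the set of points of $D(\mathbb F_{q^n})$ lying over $T$. Call $T$ **thick** if there are $\varepsilon>0$ and an infinite set $\mathcal N$ of positive integers such that:

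* every positive integer divides all but finitely many $n\in\mathcal N$;
* $|T(n)|\ge\varepsilon q^n$ for all $n\in\mathcal N$.

Finite sets are not thick. If a finite union is thick, then so is one of its members.

**Lemma 2.** *Let $K'/K$ be finite Galois, and let $\sigma\in\operatorname{Gal}(K'/K)$ act trivially on the constant field $k'$ of $K'$. If $\Omega$ has density one, then the places in $\Omega$ with Frobenius conjugate to $\sigma$ form a thick set. In particular $\Omega$ is thick.*

*Proof.* By Chebotarev's theorem there is $c>0$ such that, for $n$ divisible by $[k':k]$, there are $(c+o(1))q^n/n$ places of degree $n$ with this Frobenius class. For every $M$,
$$\liminf_{M\mid n}\ nq^{-n}\,\#\{v\notin\Omega:\deg v=n\}=0,$$
since otherwise the complement of $\Omega$ would have positive lower density. So for each $m$ some multiple $n$ of $m!\,[k':k]$ gives at least $cq^n/2$ points. ∎

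## 3. Constant groups: the reduced part

In Sections 3 and 4 we are in case (c). We write $F$ for the Frobenius endomorphism and shrink $D$ so that $\Gamma\subset G(D)$.

The endomorphism $F$ satisfies a monic integer polynomial whose complex roots have modulus $q^{1/2}$ or $q$. In particular, $F$ divides a positive integer in $\mathbb Z[F]$. The subgroups $F^n\Gamma$ and $(F^n-1)\Gamma$ have finite index in $\Gamma$.

The limit $e=\lim F^{m!}$ is an idempotent endomorphism of $\widehat\Gamma$. As in [CV1], the point $(ex)_v$ is the reduction of $x_v$, regarded as an element of $G(k_v)\subset G(K_v)$. For $P\in D(\mathbb F_{q^n})$, evaluation at $P$ extends to $\widehat\Gamma$ and kills $(F^n-1)\widehat\Gamma$.

Fix a locally closed embedding $G\subset\mathbb P^s_k$. Let $h(\gamma)$ be the degree of $\gamma^*\mathcal O(1)$ on the smooth completion of $D$. On a finite open cover of $G\times G$, addition and subtraction are given by bihomogeneous forms of bidegree at most $(C,C)$, for some $C\ge1$. Thus
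$$h(F\gamma)=q\,h(\gamma),\qquad h(\gamma\pm\gamma')\le C\big(h(\gamma)+h(\gamma')\big).\tag{2}$$

**Lemma 3.** *Fix $r$ with $q^r\ge2C^2$. There is a constant $c$ such that, whenever $r\mid n$, every class in $\Gamma/(F^n-1)\Gamma$ has a representative of height at most $cq^n$.*

*Proof.* Choose representatives of $\Gamma/F^r\Gamma$, all of height at most $c_0$, and call them digits. Every class modulo $F^n\Gamma$ contains a sum $a=\sum_{i<n/r}F^{ri}b_i$ with the $b_i$ digits. Induction on $n/r$, using (2) and $q^r\ge 2C$, gives $h(a)\le c_0q^n$.

Let $\gamma$ have least height in its class modulo $F^n-1$. Write $\gamma=a+F^n\gamma'$ with $a$ as above. Then $a+\gamma'$ lies in the same class, and $h(\gamma')\le Cq^{-n}(h(\gamma)+h(a))$. Hence
$$h(\gamma)\le h(a+\gamma')\le Ch(a)+\tfrac12\big(h(\gamma)+h(a)\big).$$
So $h(\gamma)\le(2C+1)c_0q^n$. ∎

Fix an infinite set $\mathcal N$ of positive integers and a nonprincipal ultrafilter on it. The phrase "almost all $n$" refers to this ultrafilter. A sequence $(y_n)$ of $\bar K$-points of a variety defines a point $y$ over the ultrapower of $\bar K$. It lies on a given closed subvariety if and only if almost all $y_n$ do.

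Fix a nonconstant $t\in k[D]$ and put
$$u=(t^{q^n})_n.$$

**Lemma 4.** *For any sequence $\gamma_n\in\Gamma$ there are $N\ge1$ and $\beta\in\Gamma$ such that $u$ is transcendental over $K(\delta)$, where $\delta_n=N\gamma_n-F^n\beta$.*

*Proof.* Put $\tau=(t,1-t)\in\mathbb G_m^2(K)$ and $w_n=(F^n\tau,\gamma_n)$. These points lie in the $F$-stable group $\tau^{\mathbb Z}\times\Gamma$. Let $W$ be the locus of $w$ over $\bar K$. By Theorem MS, almost all $w_n$ lie in a single subset of $W$ of the form described there. Let $H$ be its subgroup.

The first projection of $W$ lies in the line $X_1+X_2=1$. This line contains no $\tau^m$ with $m<0$, as one sees at a zero of $t$. Hence $H$ projects trivially to $\tau^{\mathbb Z}$, and we regard it as a subgroup of $\Gamma$.

Let $B$ be the Zariski closure of $H$, and let $\pi:G_{\bar K}\to G_{\bar K}/B$ be the quotient map. We have $w_n+B\subset W$ for almost all $n$. As $w$ is generic in $W$, it follows that $W$ is $B$-stable. With transcendence degrees taken over $\bar K$, this gives
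$$\operatorname{trdeg}(u,\gamma)=\dim B+\operatorname{trdeg}(u,\pi\gamma).\tag{3}$$

Projecting to $G$, we have
$$\gamma_n\in b_0+\sum_iF^{m_i(n)}b_i+H,$$
where each $b_i$ has a positive multiple in $\Gamma$. Let $I$ be the set of $i$ for which $m_i(n)-n$ equals a constant $c_i$ for almost all $n$. Choose an integer $c\ge0$ bounding all $|c_i|$. Choose $N$ such that $Nb_i=F^c\beta_i$ with $\beta_i\in\Gamma$ for $i\in I$, and put $\beta=\sum_{i\in I}F^{c+c_i}\beta_i$. Then
$$\pi\delta_n=N\pi\Big(b_0+\sum_{i\notin I}F^{m_i(n)}b_i\Big).$$
So $\pi\delta$ is algebraic over the field generated over $k$ by $t$ and the elements $t_i=(t^{q^{m_i(n)}})_n$ with $i\notin I$.

The element $u$ is transcendental over this field. To see this, group the sequences $0$ and $m_i(n)$, $i\notin I$, into classes whose differences are bounded along the ultrafilter. Keep one sequence from each class; this does not change the algebraic closure of the field. The remaining sequences, together with $n$, have pairwise distances tending to infinity. So the distinct monomials of any fixed polynomial over $k$ evaluate to distinct powers of $t$ for almost all $n$, and there is no algebraic relation.

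Finally, $(F^n\beta)_n$ is algebraic over $k(u)$ and multiplication by $N$ is finite. So (3) also holds with $\delta$ in place of $\gamma$. Therefore
$$\operatorname{trdeg}(u,\delta)=\dim B+1+\operatorname{trdeg}(\pi\delta)\ge1+\operatorname{trdeg}(\delta).\qquad∎$$

The next lemma is the central step.

**Lemma 5.** *Let $Z\subset G$ be closed and defined over $k$. Let $y_n\in\Gamma$, and let $c,\varepsilon>0$. Suppose that $u$ is transcendental over $K(y)$ and that, for almost all $n$,*

* *$h(y_n)\le cq^n$;*
* *$y_n(P)\in Z$ for at least $\varepsilon q^n$ points $P\in D(\mathbb F_{q^n})$.*

*Then $y_n\in Z(K)$ for almost all $n$.*

*Proof.* Let $V$ be the locus of $y$ over $K$, and let $d=\dim V$. Suppose $V\not\subset Z_K$. The generic points $\zeta_i$ of $V\cap Z_K$, if there are any, have transcendence degree at most $d-1$ over $K$.

*Step 1: counting conditions.* For any $a\in G(K)$, homogeneous coordinates of $\zeta_i-a$ are given by forms over $K$, of a common degree at most $C$, in the coordinates of $\zeta_i$. The Hilbert function of the closure of $\zeta_i$ is $O(M^{d-1})$ in degree $M$. Hence there is $C_1\ge1$, **independent of $a$**, such that vanishing at all the $\zeta_i-a$ imposes at most $C_1M^{d-1}$ linear conditions over $K$ on forms of degree $M\ge1$.

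*Step 2: the auxiliary polynomial.* Fix $j\ge1$ and put $\rho=q^j$. Since $\Gamma/F^j\Gamma$ is finite, there is $a\in\Gamma$ with $y_n-a\in F^j\Gamma$ for almost all $n$. Number the coordinates so that $X_0\ne0$ at $y-a$, and so that the values there of $X_1/X_0,\dots,X_d/X_0$ form a transcendence basis of $K(y-a)=K(y)$ over $K$.

Consider polynomials $\Psi(U,X_0,\dots,X_d)$ with coefficients in the subfield $K^\rho$, of degree at most $M$ in $U$ and homogeneous of degree $M$ in the $X_i$. They form a $K^\rho$-vector space of dimension
$$(M+1)\binom{M+d}{d}>\frac{M^{d+1}}{d!}.$$
Since $[K:K^\rho]=\rho$, the equations
$$\Psi(t,\zeta_i-a)=0\quad\text{for all }i\tag{4}$$
impose at most $\rho C_1M^{d-1}$ linear conditions over $K^\rho$. So (4) has a nonzero solution $\Psi$ with
$$M=\big\lceil(d!\,C_1\rho)^{1/2}\big\rceil.$$
After scaling, the coefficients of $\Psi$ are $\rho$-th powers of elements of $k[D]$.

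*Step 3: an upper bound for the zeros.* Put
$$s_n=\Psi(t^{q^n},y_n-a),$$
a section of $(y_n-a)^*\mathcal O(M)$ over $D$. It is nonzero for almost all $n$, because $u$ and the chosen transcendence basis are algebraically independent over $K$. Its number of zeros in $D(\bar k)$, counted with multiplicity, is at most
$$M\,h(y_n-a)+Mq^n\deg t+O_j(1)\le C_2Mq^n+O_j(1).$$
Here $C_2=Cc+\deg t$ does not depend on $j$, and $O_j(1)$ is bounded independently of $n$.

*Step 4: a lower bound.* Let $\mathcal V$ be the closure of $V$ in $G\times D$. By (4), the section $\Psi(t,g-a)$, with $g$ the variable on $G$, vanishes on every component of $\mathcal V\cap(Z\times D)$ that dominates $D$. The other components lie over a fixed finite subset of $D$.

For almost all $n$, the graph of $y_n$ lies in $\mathcal V$. Also $t(P)^{q^n}=t(P)$ for $P\in D(\mathbb F_{q^n})$. Therefore $s_n$ vanishes at $\varepsilon q^n-O(1)$ points or more.

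Write $y_n-a=F^jz_n$. Near any point of $D$, choose regular homogeneous coordinates for $z_n$ with no common zero. Their $\rho$-th powers are such coordinates for $y_n-a$. In the resulting trivialization $s_n$ is a $\rho$-th power, provided $n\ge j$. So every zero of $s_n$ has multiplicity at least $\rho$.

Comparing the two bounds gives
$$\rho\big(\varepsilon q^n-O(1)\big)\le C_2Mq^n+O_j(1)$$
for arbitrarily large $n$. Thus $\varepsilon\rho\le C_2M=O(\rho^{1/2})$, which is false for large $j$. ∎

**Proposition 6.** *Let $x\in e\widehat\Gamma$ and let $Z\subset G_K$ be closed. If $x_v\in Z$ for all $v$ in a thick set $T$, then $x\in\overline{Z\cap\Gamma}$.*

*Proof.* By Lemma 1 it suffices to show $d(x)\le\dim Z$.

Expand the equations of $Z$ in a $k$-basis of $K$. The coefficient forms define a closed subset of $Z$ that is defined over $k$. It contains every point of $Z$ lying in $G(k_v)$, since $K$ and $k_v$ are linearly disjoint over $k$. As $x_v\in G(k_v)$, we may assume that $Z$ is defined over $k$.

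Take $\varepsilon$ and $\mathcal N$ from the definition of thickness. By Lemma 3, for large $n\in\mathcal N$ there is $\gamma_n\in\Gamma$ of height $O(q^n)$ with $\gamma_n\equiv x\bmod(F^n-1)\widehat\Gamma$. Take $N$ and $\beta$ from Lemma 4, and put
$$y_n=N\gamma_n-(F^n-1)\beta=\delta_n+\beta.$$
Then $h(y_n)=O(q^n)$ by (2), and $u$ is transcendental over $K(y)=K(\delta)$. Moreover $y_n\equiv Nx\bmod(F^n-1)\widehat\Gamma$, so $y_n(P)\in[N]Z$ for all $P\in T(n)$.

Lemma 5 gives $y_n\in[N]Z$ for infinitely many $n\in\mathcal N$. For these $n$ we also have $F^ny_n\in[N]Z$.

On any quotient $\Gamma/m\Gamma$, we have $F^n=e$ and $F^n(F^n-1)=0$ for all large $n\in\mathcal N$. Hence $F^ny_n\to Nex=Nx$. Therefore $d(x)\le d(Nx)\le\dim Z$. ∎

## 4. Frobenius descent and the constant case

The next lemma is a higher-dimensional form of the Frobenius descent in [CV1]. The use of fields of definition goes back to Abramovich and Voloch [AV].

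**Lemma 7.** *Let $x\in\widehat\Gamma$ and let $v$ be a closed point of $D$. There are $N\ge1$, $\alpha\in\Gamma$ and a semiabelian subvariety $B\subset G$ over $k$ such that $\dim B\le\operatorname{trdeg}_KK(x_v)$ and*
$$(1-e)(Nx-\alpha)\in\widehat{\Gamma\cap B}.\tag{5}$$

*Proof.* Let $L=K_v$, and let $E$ be the algebraic closure of $K$ in $L$. Then $E/K$ is separable, and $E$ and $L$ have a common $p$-basis. So $L/E$ is regular, and the locus $Y$ of $x_v$ over $E$ is geometrically integral.

*Step 1: $Y$ is a coset.* Let $\rho=q^j$, and choose $a\in\Gamma$ with $x-a\in F^j\widehat\Gamma$. Then $x_v-a\in G(L^\rho)$. The fields $E$ and $L^\rho$ are linearly disjoint over $E^\rho$, so the locus $Y-a$ of this point is defined over $E^\rho$. Consequently
$$Y_L-x_v=(Y-a)_L-(x_v-a)$$
is defined over $L^\rho$. This holds for every $j$, so its smallest field of definition lies in $\bigcap_jL^{q^j}=k_v$.

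Thus $Y_L=x_v+B'_L$, where $B'\subset G_{k_v}$ is geometrically integral and contains $0$. The condition $z+B'\subset Y$ on $z$ is closed and defined over $E$. It holds at $x_v$, hence on all of $Y$. So $B'+B'\subset B'$. By dimension $b+B'=B'$ for every $b\in B'$, so $B'$ is a semiabelian subvariety. Its dimension is $\operatorname{trdeg}_KK(x_v)$.

*Step 2: a multiple of the coset meets $\Gamma$.* Let $\pi:G_{k_v}\to G'=G_{k_v}/B'$ be the quotient map. Then $c=\pi(x_v)$ lies in $G'(K')$ for some finite extension $K'$ of $Kk_v$ inside $E$. Choose a ring $O$ of $S$-integers of $K'$ such that $\Lambda=G'(O)$ contains $c$ and $\pi\Gamma$. The group $\Lambda$ is finitely generated, by the Mordell–Weil and unit theorems.

Let $\Phi$ denote the Frobenius endomorphism over $k_v$, both on $G$ and on $G'$. Then $\Lambda\cap\Phi^jG'(L)=\Phi^j\Lambda$, because $\Phi$ is finite and purely inseparable, $L/K'$ is separable, and $O$ is normal. Choosing $a_j\in\Gamma$ with $x-a_j\in\Phi^j\widehat\Gamma$, we obtain
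$$c-\pi a_j\in\Phi^j\Lambda\qquad\text{for all }j.\tag{6}$$

Let $\Lambda'$ be $\Lambda/\pi\Gamma$ modulo torsion. The map $\Phi$ is injective on $\Lambda'$, hence bijective on the lattice $\bigcap_j\Phi^j\Lambda'$. All its eigenvalues have modulus greater than 1, so this lattice is zero. By (6), $Nc=\pi\alpha$ for some $N\ge1$ and $\alpha\in\Gamma$.

*Step 3: conclusion.* By (6) again, $\pi(Nx-\alpha)=N(\pi x-c)$ lies in $\bigcap_j\Phi^j\widehat\Lambda$. On this intersection $e=\lim\Phi^{m!}$ is the identity. Hence $(1-e)(Nx-\alpha)$ lies in $\ker(\widehat\Gamma\to\widehat\Lambda)=\widehat{\Gamma\cap B'}$.

The group $\Gamma\cap B'$ lies in every $\operatorname{Gal}(k_v/k)$-conjugate of $B'$. Let $B$ be the reduced identity component of the intersection of these conjugates. Multiplying $N$ and $\alpha$ by the finite index $[\Gamma\cap B':\Gamma\cap B]$ gives (5). ∎

**Theorem 8.** *In case (c), let $x\in\widehat\Gamma$ and let $Z\subset G_K$ be closed. If $x_v\in Z$ for all $v$ in a thick set $T$, then $x\in\overline{Z\cap\Gamma}$.*

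*Proof.* Again it suffices to show $d(x)\le\dim Z$. Among all triples $(B,N,\alpha)$ satisfying (5), choose one with $\dim B$ minimal. By Lemma 7, $\operatorname{trdeg}_KK(x_v)\ge\dim B$ for every $v$.

Replace $x$ by $Nx-\alpha$ and $Z$ by $[N]Z-\alpha$. This is permitted by Lemma 1, and it does not change these transcendence degrees. Now $x=ex+b$ with $b\in\widehat{\Gamma\cap B}$.

Thus $x_v$ lies in the coset $(ex)_v+B$, which is defined over $Kk_v$. By the bound on the transcendence degree, $x_v$ is generic in this coset. So for $v\in T$ the point $(ex)_v$ lies in the closed, $B$-stable set
$$Z_0=\{z:z+B\subset Z\}.$$
Proposition 6 gives $ex\in\overline{Z_0\cap\Gamma}$. Adding $b$ gives $x\in\overline{Z_0\cap\Gamma}$, and $Z_0\subset Z$. ∎

With Lemma 2, this proves **Theorem A(c)**.

The places of a finite extension that lie over a set of density one again have density one. So in case (b) we may assume that the torus is split. Then $F$ is the $q$-th power map, and every subgroup is $F$-stable. This proves **Theorem A(b)**.

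## 5. Arbitrary abelian varieties

Call a subvariety *special* if it has the form given in Theorem H, over some algebraically closed extension field. The next lemma is a variant of the continuous forms of Mordell–Lang used in [PV] and [C]. We deduce it from Theorem H using Rössler's lifting argument [R].

**Lemma 9.** *Let $A/K$ be an abelian variety, $Z\subset A$ closed, and $x\in\widehat{A(K)}$. There is a closed $Y\subset Z$, all of whose geometric components are special, such that $x_v\in Z$ implies $x_v\in Y$.*

*Proof.* Choose $b_j\in A(K)$ such that $a_j=\sum_{i<j}p^ib_i$ satisfies $x-a_j\in p^j\widehat{A(K)}$ for all $j$. The Zariski closures of the sets
$$Z(K^{\rm sep})\cap\big(a_j+p^jA(K^{\rm sep})\big)$$
decrease, so they stabilize at a closed set $Y$ defined over $K$.

Suppose $x_v\in Z$, and write $x_v=a_j+p^jz$ with $z\in A(K_v)$. Since $K_v/K$ is separable, the locus of $z$ over $K$ has dense $K^{\rm sep}$-points. Each such point $z'$ satisfies $a_j+p^jz'\in Z$. Hence $x_v\in Y$.

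Let $Y'$ be a geometric component of $Y$, of dimension $d$. After a finite separable extension it is defined over $K$. We construct a finitely generated group that meets $Y'$ densely.

*Step 1: a formal point.* Shrink $D$ so that $A$ extends to an abelian scheme $\mathcal A/D$. Let $\mathcal Y_j\subset\mathcal A$ be the reduced closure of
$$\Sigma_j=\{z\in A(K^{\rm sep}):a_j+p^jz\in Y'\}.$$
Each set $a_j+p^j\Sigma_j$ is dense in $Y'$. The maps $z\mapsto b_j+pz$ send $\mathcal Y_{j+1}$ to $\mathcal Y_j$, and the composites $\mathcal Y_j\to\mathcal Y_0$ are finite and surjective.

Fix a closed point $w\in D$. The fibre of $\mathcal Y_0$ at $w$ has dimension $d$. Choose a point $\eta_0$ of this fibre, of transcendence degree $d$ over $k_w$, with values in an algebraically closed field $\kappa$. An inverse limit of nonempty finite sets is nonempty, so $\eta_0$ lifts to a compatible sequence $\eta_j\in\mathcal Y_j(\kappa)$.

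Let $\varpi\in K$ be a uniformizer at $w$, and put $R=\kappa[[\varpi]]$. Lift $\eta_j$ to $\tilde\eta_j\in\mathcal A(R)$, and put $y_j=a_j+p^j\tilde\eta_j$. The kernel of $\mathcal A(R/\varpi^{j+1})\to\mathcal A(\kappa)$ is killed by $p^j$. So $y_{j+1}\equiv y_j\bmod\varpi^{j+1}$, and the $y_j$ converge to a point $y\in\mathcal A(R)$ lifting $\eta_0$.

*Step 2: $y$ lies on $\mathcal Y_0$.* Shrink $D$ around $w$ so that $\varpi:D\to\mathbb A^1$ is étale. Let $\theta:\mathcal O_D\to\mathcal O_D[\epsilon]/(\epsilon^{j+1})$ be the Taylor expansion given by $\varpi\mapsto\varpi+\epsilon$. It extends uniquely to $K^{\rm sep}$. Regard
$$\mathcal S=\mathcal Y_j\times_k\operatorname{Spec}k[\epsilon]/(\epsilon^{j+1})$$
as a $D$-scheme through $\theta$.

Since $\mathcal A/D$ is smooth, the inclusion of $\mathcal Y_j$ extends locally on $\mathcal S$ to a $D$-morphism $\lambda$ into $\mathcal A$. The multiple $p^j\lambda$ does not depend on the extension. We therefore get a morphism $\psi=a_j+p^j\lambda:\mathcal S\to\mathcal A$.

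On the thickening of a point $z\in\Sigma_j$, we can compute $\psi$ using the extension $\theta(z)$. The result is $\theta(a_j+p^jz)$, which factors through $\mathcal Y_0$. As $\Sigma_j$ is dense in the reduced scheme $\mathcal Y_j$, these thickenings are schematically dense in $\mathcal S$. So $\psi$ factors through $\mathcal Y_0$.

The thickening of $\eta_j$ is the $D$-scheme $\operatorname{Spec}R/\varpi^{j+1}$, and there $\psi$ equals $y_j$. Letting $j$ grow gives $y\in\mathcal Y_0(R)$.

*Step 3: the orbit of $y$.* Let $\sigma$ act on $\kappa((\varpi))$ by raising coefficients to the power $|k_w|$. Its fixed field is $K_w$. Let $f$ be the characteristic polynomial of Frobenius on $\mathcal A_w$. Then $f(\sigma)\tilde\eta_j$ reduces to zero, and $\sigma$ fixes $a_j$. Hence $(\sigma-1)f(\sigma)y_j\equiv0\bmod\varpi^{j+1}$, and so $(\sigma-1)f(\sigma)y=0$. Since $f$ is monic, the points $\sigma^iy\in Y'$, $i\ge0$, generate a finitely generated group.

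The Zariski closure $W$ of these points satisfies $\sigma W\subset W$, so $\sigma W=W$ by noetherianity. Therefore $W$ is defined over $K_w$. The point $y$ has transcendence degree at least $d$ over $K_w$, because its reduction has transcendence degree $d$ over $k_w$. So $W$ is all of $Y'$, and Theorem H applies. ∎

The next lemma adapts [C, Proposition 3.1] to thick sets. That argument builds on work of Serre [Se] and Stoll [St].

**Lemma 10.** *Let $A_1,\dots,A_r$ be abelian varieties over $K$, and let $\xi_i\in\widehat{A_i(K)}$ have infinite order. If $\Omega$ has density one, then $\{v\in\Omega:\xi_{i,v}\ne0\text{ for all }i\}$ is thick.*

*Proof.* We may replace each $\xi_i$ by any $\widehat{\mathbb Z}$-multiple of infinite order. So assume $\xi_i\in A_i(K)\otimes\mathbb Z_{\ell_i}$ for a prime $\ell_i$, possibly equal to $p$. Put $\mathcal G=\operatorname{Aut}(\bar K/K)$ and $\mathbb T_i=\varprojlim A_i(\bar K)[\ell_i^j]$. Let $c_i:\mathcal G\to\mathbb T_i$ be a Kummer cocycle of $\xi_i$.

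Call $v$ *good* if every $A_i$ has good reduction at $v$ and its $p$-rank does not drop there. All but finitely many places are good. At a good place, reduction is bijective on geometric torsion points. So $A_i(K_v^{\rm perf})$ has finite torsion. Also, the eigenvalues of Frobenius on $\mathbb T_i$ are algebraic numbers all of whose conjugates have modulus $|k_v|^{1/2}$.

We treat each index separately, and drop it from the notation.

*Case 1: the class of $c$ is torsion.* We show that $\xi_v\ne0$ at every good $v$. Replacing $\xi$ by a multiple, assume the class is zero. Choose $a_j\in A(K)$ congruent to $\xi$ modulo $\ell^j$. Then $a_j=\ell^jb_j$ with $b_j\in A(K^{\rm perf})$.

If $\xi_v=0$, then also $a_j=\ell^jb_j'$ with $b_j'\in A(K_v)$. A fixed power $\ell^m$ kills all the $b_j-b_j'$. So $\ell^mb_j$ is rational over $K^{\rm perf}\cap K_v=K$. Then $a_j\in\ell^{j-m}A(K)$ for all $j\geq m$, which forces $\xi=0$, a contradiction.

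*Case 2: the class of $c$ is not torsion.* Let $\mathcal H\subset\mathcal G$ be the subgroup acting trivially on $\bar k$ and on all the $\mathbb T_i$. We show that $c|_{\mathcal H}\ne0$.

Otherwise $c$ factors through $\mathcal G/\mathcal H\subset\widehat{\mathbb Z}\times\prod\operatorname{GL}(\mathbb T_i)$. It vanishes on any closed subgroup of order prime to $\ell$ that acts trivially on $\mathbb T$. So it factors through a compact $\ell$-adic Lie group
$$H\subset\mathbb Z_\ell\times(\text{a finite group})\times\prod_{\ell_i=\ell}\operatorname{GL}(\mathbb T_i).$$

Let $\phi\in H$ be a Frobenius element at a good place, and put $V=\mathbb T\otimes\mathbb Q$. Since $\phi-1$ is invertible on $V$, we can change $c$ by a $V$-valued coboundary so that $c(\phi)=0$. Then $c(\phi g\phi^{-1})=\phi\,c(g)$.

The continuous homomorphism $g\mapsto(c(g),g)\in V\rtimes H$ is analytic, and $dc:\operatorname{Lie}H\to V$ commutes with $\phi$. The eigenvalues of $\phi$ on $\operatorname{Lie}H$ have complex modulus 1, and those on $V$ do not. So $dc=0$, and this homomorphism agrees with $g\mapsto(0,g)$ on an open subgroup. By restriction and corestriction, the class of $c$ with coefficients in $V$ is zero. This contradicts the assumption of Case 2.

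*Conclusion.* For each $i$ in Case 2, the map $c_i|_{\mathcal H}$ is a nonzero homomorphism to a torsion-free group. Its kernel therefore has Haar measure zero. Choose $\sigma\in\mathcal H$ outside all these kernels, and choose $j$ with $c_i(\sigma)\notin\ell_i^j\mathbb T_i$ for these $i$.

Let $K'/K$ be a finite Galois extension through which the actions and cocycles modulo $\ell_i^j$ factor. Suppose $v$ is unramified in $K'$, with Frobenius $\sigma|_{K'}$ at some place above it. On the decomposition group the action modulo $\ell_i^j$ is trivial and the cocycle is nonzero. So $\xi_{i,v}\notin\ell_i^jA_i(K_v)$ for each $i$ in Case 2. Since $\sigma$ fixes $\bar k$, Lemma 2 finishes the proof. ∎

### Proof of Theorem A(a)

By Lemma 1, it suffices to prove $d(x)\le\dim Z$ whenever $x_v\in Z$ on a set $\Omega$ of density one.

*Step 1: reduction to a product.* By Poincaré reducibility, $G$ is $K$-isogenous to a product $A'\times A_1$ such that $A'_{\bar K}$ is isogenous to an abelian variety defined over $\bar k$, while $(A_1)_{\bar K}$ has no nonzero isogeny factor of that kind. Choose a finite normal extension $K'/K$, with constant field $k'$, and an isogeny $\varphi:A'_{K'}\to(A_0)_{K'}$ with $A_0$ defined over $k'$. Let $F$ be the Frobenius of $A_0/k'$.

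Homomorphisms over $K'$ between constant abelian varieties are defined over $k'$, so they commute with Frobenius. Hence $\varphi^{-1}F\varphi\in\operatorname{End}(A'_{K'})\otimes\mathbb Q$ does not depend on the pair $(A_0,\varphi)$. It is therefore invariant under $\operatorname{Aut}(K'/K)$, and so lies in $\operatorname{End}(A')\otimes\mathbb Q$. It follows that the group $\Gamma_0$ of points of $A_0(K')$ having a positive multiple in $\varphi(A'(K))$ is $F$-stable. It contains $\varphi(A'(K))$ with finite index.

Put $\Gamma_1=A_1(K)$, and then rename $K'$ as $K$. By Lemma 1(2), we may assume
$$G=A_0\times A_1,\qquad\Gamma=\Gamma_0\times\Gamma_1,\qquad x=(x^0,x^1).$$
Further finite extensions of $K$, with $\Gamma$ kept fixed, are harmless.

*Step 2: special subvarieties are products.* The varieties $A_0$ and $A_1$ have no common geometric isogeny factor. So every abelian subvariety of $G$ is a product $B^0\times B^1$ with $B^0\subset A_0$ and $B^1\subset A_1$. Every homomorphism from it to an abelian variety defined over $\bar k$ kills $B^1$. Hence a special subvariety is the product of its two projections, and the second projection is a coset.

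After extending $K$, the set given by Lemma 9 therefore has the form
$$Y=\bigcup_iY_i\times(c_i+B_i)\subset Z,$$
with $Y_i\subset A_0$ closed, $c_i\in A_1(K)$, and $B_i\subset A_1$ an abelian subvariety.

*Step 3: choosing a component.* Let $\pi_i:A_1\to A_1/B_i$ be the quotient map, and put $\xi_i=\pi_i(x^1-c_i)$. Apply Lemma 10 to those $\xi_i$ that have infinite order. We obtain a thick set of places at which $x_v$ lies on some component whose $\xi_i$ is torsion. A single such index $i$ serves for a thick subset. For this $i$, Theorem 8 gives $x^0\in\overline{Y_i\cap\Gamma_0}$.

Choose $N\ge1$ with $N\xi_i=0$. The rational point $N\pi_ic_i=\pi_i(Nx^1)$ lies in the closure of $\pi_i\Gamma_1$, so it equals $\pi_i\alpha$ for some $\alpha\in\Gamma_1$. Thus $Nx^1\in\alpha+\widehat{\Gamma_1\cap B_i}$. We conclude that
$$d(x)\le d(Nx)\le\dim Y_i+\dim B_i\le\dim Z.\qquad∎$$

## 6. Proofs of the corollaries

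**Corollary B.** By compactness, $\overline{A(K)}$ is the image of $\widehat{A(K)}$. So Theorem A(a) gives (1).

Poonen and Voloch also state their conjecture for infinite constant fields $k$, with $\Omega$ cofinite, and they prove it in characteristic zero [PV, Theorem A]. Suppose $k$ is infinite of characteristic $p$. The kernel $\Gamma\subset A(K)$ of reduction at one good place in $\Omega$ is open, and it is finitely generated by the Lang–Néron theorem. After a rational translation, the adelic point in question lies in the closure of $\Gamma$.

If $k$ is algebraic over $\mathbb F_p$, then $A$, $X$ and $\Gamma$ are defined over a global subfield. The point comes from $\widehat\Gamma$, and Theorem A(a) over that subfield applies.

Otherwise $A$ and $\Gamma$ are defined over a function field whose constant field is infinite and finitely generated, hence Hilbertian. By Néron's specialization theorem [L, Chapter 9, §6], reduction is injective on $\Gamma$ at infinitely many places. So $\Gamma$ is discrete, hence closed, and the point is rational. ∎

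**Corollary C.** For each nonzero ideal of $R$, the elements of $\widehat\Gamma$ that solve the system modulo that ideal form a nonempty closed set. These sets have the finite intersection property. A point $x$ in their intersection satisfies $f_i(x_v)=0$ for all $i$ and all $v\notin S$. Apply Theorem A(b). ∎

**Corollary D.** If $A$ has finite Tate–Shafarevich group, then $A(\mathbb A_K)^{\rm Br}=\overline{A(K)}$ [PV, §4]. Part 1 now follows from (1) and functoriality of the Brauer set.

For part 2, by [CV2, Theorem 1.1] we may assume that $X$ is isotrivial. Embed $X$ in $J^1=\operatorname{Pic}^1_X$, a torsor under the Jacobian $J$. Choose a finite Galois extension $K'/K$ over which $X$ is constant and has a point. This is possible because isomorphism schemes of curves of genus at least 2 are unramified. The Tate–Shafarevich group of the constant abelian variety $J_{K'}$ is finite [M].

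Let $z\in X(\mathbb A_K)^{\rm Br}$. By corestriction, its image in $J^1(\mathbb A_{K'})$ is orthogonal to $\operatorname{Br}J^1_{K'}$. So $z=P+y$ with $P\in J^1(K')$ and $y\in\widehat{J(K')}$. Theorem A(a), applied to the subscheme $\{0\}$, shows that $\widehat{J(K')}$ injects into $J(\mathbb A_{K'})$. Galois invariance of $z$ therefore gives
$$\sigma P-P=y-\sigma y\qquad\text{for all }\sigma\in\operatorname{Gal}(K'/K).$$

This finite linear system in $y$ is solvable in $\widehat{J(K')}$, hence in $J(K')$. So $J^1(K)\ne\emptyset$, and we may take $P\in J^1(K)$. Then $y$ is Galois invariant, so $y\in\widehat{J(K)}$ by exactness of completion. Theorem A(a) for $X-P\subset J$ shows that $z\in\overline{X(K)}$. ∎
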